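\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Cset{\mathbb{C}}
\def\Rset{\mathbb{R}}
\def\Zset{\mathbb{Z}}
\def\Fset{\mathbb{F}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Counterexamples to Yoccoz's conjecture]{Complementary series over strata of translation surfaces: counterexamples to Yoccoz's conjecture}
\author{Claude}
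\date{Autonomous unpublished manuscript}


\begin{abstract}
Yoccoz's extension of Selberg's eigenvalue conjecture predicts that $\lambda_1\geq 1/4$ for every connected component of a stratum of translation surfaces and for all of its congruence covers. We disprove it in every genus $g\geq 2$. It fails for $\cH(2)$ at level $3$, where $\lambda_1\leq 4/27$, and for some non-hyperelliptic components at level $2$. For the hyperelliptic components themselves, and hence for the Veech--McMullen families over them, $\lambda_1\leq 16/(2g-1)$. In particular, the rate of mixing of the Teichm\"uller flow has no positive lower bound independent of the genus.
\end{abstract}
\maketitle

\tableofcontents

\section{Congruence covers of strata of translation surfaces}

\subsection{Definitions and notation}

Let $\cC$ be a connected component of a stratum of translation surfaces $(X,\omega)$ of genus $g\geq 2$. We name the components as in \cite{KZ}. Surfaces of every area are allowed, and $\sys$ denotes the length of a shortest saddle connection.

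For $q\geq 1$, the \emph{congruence cover} $\cC[q]$ is the connected orbifold cover of $\cC$ defined by the kernel of the monodromy action on $H_1(X,\Zset/q\Zset)$. Thus $\cC[1]=\cC$. The unit area locus of $\cC[q]$ carries the Masur--Veech probability measure, which is invariant and ergodic under $SL(2,\Rset)$. We write $g_t=\mathrm{diag}(e^t,e^{-t})$ for the Teichm\"uller flow and $r_\theta$ for the rotations.

More generally, let $\cM$ be a connected finite cover of a component of a stratum of abelian or quadratic differentials. Let $\mu$ be an ergodic $SL(2,\Rset)$-invariant probability measure on its unit area locus. The Casimir operator acts on the rotation invariant functions in $L^2(\mu)$ as the non-negative Laplacian along Teichm\"uller discs, which we normalize to have curvature $-1$. We denote by
\begin{itemize}
\item $\lambda_1(\mu)$ the bottom of its spectrum on functions of mean zero;
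\item $\cN(\mu,\lambda)$ the dimension of its spectral subspace for $[0,\lambda]$.
\end{itemize}
For the Masur--Veech measure we write $\lambda_1(\cM)$ and $\cN(\cM,\lambda)$. Complementary series occur in $L^2(\mu)$ exactly when $\lambda_1(\mu)<1/4$.

Passing to a finite cover cannot increase $\lambda_1$. Hence the upper bounds below remain valid if one labels the zeros, or replaces $q$ by a multiple of $q$.

\subsection{Basic properties of the spectrum}

If $u\in L^2(\mu)$ is rotation invariant, with spectral measure $\sigma_u$, then
\begin{equation}\label{e.spherical}
\langle u\circ g_t,u\rangle=\int\varphi_\lambda(t)\,d\sigma_u(\lambda),
\end{equation}
where, for $\lambda=s(1-s)$, the spherical function is
$$\varphi_\lambda(t)=\frac1{2\pi}\int_0^{2\pi}(e^{2t}\cos^2\theta+e^{-2t}\sin^2\theta)^{-s}\,d\theta .$$
We use the following standard properties, for $t\geq0$.
\begin{itemize}
\item[(S1)] For $\lambda\geq 0$, one has $-1\leq\varphi_\lambda\leq1$, and $\varphi_\lambda(t)=1-\lambda t^2+o(t^2)$ as $t\to0$.
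\item[(S2)] If $0\leq s<1/2$, then $e^{-2st}\leq\varphi_\lambda(t)\leq C_se^{-2st}$, and $|\varphi_{\lambda'}|\leq\varphi_\lambda$ for all $\lambda'\geq\lambda$.
\end{itemize}

\subsection{Yoccoz's conjecture and hyperelliptic components}

In genus one, the covers $\cC[q]$ correspond to the principal congruence subgroups of $SL(2,\Zset)$. Selberg \cite{Se} proved $\lambda_1\geq3/16$ for them, and conjectured $\lambda_1\geq1/4$. The following extension is attributed to Yoccoz. See Avila--Gou\"ezel \cite{AG} for the question, and Magee \cite{Ma} for this formulation.

\begin{conjecture}
For every component $\cC$ and every $q$, one has $\lambda_1(\cC[q])\geq1/4$.
\end{conjecture}

\begin{remark}\label{r.AG}
Avila, Gou\"ezel and Yoccoz \cite{AGY} proved that $\lambda_1(\cC)>0$. Avila and Gou\"ezel \cite{AG} proved that $\cN(\cC,\lambda)$ is finite for every $\lambda<1/4$. So the spectrum of $\cC$ below $1/4$ consists of eigenvalues. Complementary series were known to occur for specially constructed Teichm\"uller curves: see \cite{AG} and Matheus--Weitze-Schmith\"usen \cite{MW}. We know of no earlier example for the Masur--Veech measure of a component or of a congruence cover.
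\end{remark}

\begin{remark}
Magee \cite{Ma} obtained, for each $\cC$, a positive lower bound for $\lambda_1(\cC[q])$ that is uniform over the levels coprime to a fixed integer. This is one of the main applications of the determination of the Rauzy--Veech groups, which is due to Avila, Matheus and Yoccoz \cite{AMY1} in the hyperelliptic case and to Guti\'errez-Romo \cite{GR} in general.
\end{remark}

The Veech--McMullen family $\mathcal F_{r,\ell}$ studied in \cite{AMY2} consists of the curves $y^{2r}=\prod_{i=1}^\ell(x-x_i)$ with the forms $c\,dx/y^r$. For $r=1$ it is $\cH^{hyp}(2g-2)$ if $\ell=2g+1$, and $\cH^{hyp}(g-1,g-1)$ if $\ell=2g+2$. Taking the quotient by the deck group maps $\mathcal F_{r,\ell}$ equivariantly onto $\mathcal F_{1,\ell}$.

Our starting point is a homogeneity property of this family. Normalize $c=1$. Multiplying all the $x_i$ by $e^z$ multiplies the form by $e^{-(\ell-2)z/2}$. Along a Teichm\"uller disc, the differences $x_i-x_j$ therefore behave like holomorphic modular forms of weight $2/(\ell-2)$. We shall see that forms of small weight force small eigenvalues.

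\subsection{Statement of the main results}

\begin{theorem}\label{t.A}
Yoccoz's conjecture is false in every genus $g\geq2$. More precisely:
\begin{itemize}
\item[(a)] $\lambda_1(\cH(2)[3])\leq 4/27$;
\item[(b)] for $g\geq3$,
$$\lambda_1(\cH^{hyp}(2g-2)[4])\leq\frac{21}{20(2g-1)};$$
\item[(c)] the non-hyperelliptic components $\cH^{odd}(4)$, $\cH(3,1)$ and $\cH^{even}(6)$ satisfy
$$\lambda_1(\cH^{odd}(4)[2])\leq\frac6{25},\quad \lambda_1(\cH(3,1)[2])\leq\frac7{48},\quad \lambda_1(\cH^{even}(6)[2])\leq\frac4{49};$$
\item[(d)] if $\cC_g$ is either hyperelliptic component in genus $g$, then
$$\lambda_1(\cC_g)\leq\frac{16}{2g-1},$$
so the conjecture fails for $\cC_g$ at every level, including $q=1$, when $g\geq33$;
\item[(e)] for every $0<s<1/2$,
$$\liminf_{g\to\infty}\frac{\log\cN(\cC_g,s(1-s))}{\sqrt g}\geq\pi\sqrt{2s/3}.$$
\end{itemize}
\end{theorem}

Since $4/27<3/16$, even the analogue of Selberg's theorem with the constant $3/16$ fails in genus two. By (d), no positive constant works for all components. By (e), every interval $(0,\varepsilon)$ contains at least $e^{c(\varepsilon)\sqrt g}$ eigenvalues of $\cC_g$ when $g$ is large. Pulling back functions gives (d) and (e) for all the Veech--McMullen families over $\cC_g$.

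The theorem limits the speed in the exponential mixing theorem of \cite{AGY}.

\begin{corollary}
For $g\geq33$ there is a smooth, compactly supported function $u$ of mean zero on the unit area locus of $\cC_g$ such that, for all large $t$,
$$\langle u\circ g_t,u\rangle\geq\exp\Big(-\frac{64\,t}{2g-1}\Big).$$
\end{corollary}

\begin{proof}
By (d) and Remark \ref{r.AG}, there is an eigenvalue $s(1-s)\leq16/(2g-1)$ with $0<s<1/2$. Then $2s\leq 64/(2g-1)$. By density, we can choose a rotation invariant $u$ of the required kind that is not orthogonal to the eigenspace. Apply (S2) to \eqref{e.spherical}. This eigenvalue contributes at least a positive multiple of $e^{-2st}$. The rest of $[0,1/4)$ contributes a non-negative amount, and $[1/4,\infty)$ contributes $o(e^{-2st})$. A multiple of $u$ therefore works.
\end{proof}

The method also applies to other invariant measures and to quadratic differentials.

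\begin{theorem}\label{t.B}
Every ergodic $SL(2,\Rset)$-invariant probability measure on $\cH(2)[3]$ has $\lambda_1\leq2/9$. In particular, every Teichm\"uller curve in $\cH(2)$ has an eigenvalue in $(0,2/9]$ at level $3$.
\end{theorem}

\begin{theorem}\label{t.C}
For every $g\geq2$ there is a constant $C_g$ such that, for all $n\geq2g$, the stratum of quadratic differentials with one zero and $n$ simple poles satisfies
$$\lambda_1\big(\cQ(4g-4+n,-1^n)\big)\leq C_g/n .$$
\end{theorem}

\begin{remark}
All these estimates for $\lambda_1$ are upper bounds. We do not prove that $1/g$ is the true order of $\lambda_1(\cC_g)$. Nor do we decide the conjecture for the remaining components, such as the non-hyperelliptic components of large genus.
\end{remark}

\subsection{Organization of the paper}

Section \ref{s.forms} shows that $N$ independent holomorphic forms of weight $k$ and moderate growth give $\lambda_1\leq kN/(N-1)$. Section \ref{s.ADE} describes the components in Theorem \ref{t.A} through simple singularities, and reduces the growth condition to homogeneity. Section \ref{s.levels} exhibits the forms and proves Theorems \ref{t.A} and \ref{t.B}. Section \ref{s.quadratic} proves Theorem \ref{t.C}.

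\begin{remark}
Bounding a first eigenvalue by means of a balanced holomorphic map to projective space is the method of Hersch \cite{He} and Bourguignon--Li--Yau \cite{BLY}. Zograf \cite{Zo} used it for Fuchsian groups of finite covolume. Section \ref{s.forms} is a version for the foliation by Teichm\"uller discs, in which the weight replaces the degree. The fact that certain degrees are the same for all Teichm\"uller curves in these components is the non-varying phenomenon of Chen--M\"oller \cite{CM}.
\end{remark}

\section{Forms of small weight}\label{s.forms}

\subsection{Setting}

Let $\cM$ and $\mu$ be as in Subsection 1.1, and let $\widetilde\cM$ be the orbifold universal cover of $\cM$. Multiplication of the flat charts by $e^z$ lifts to an action of $z\in\Cset$ on $\widetilde\cM$.

\begin{definition}\label{d.form}
A \emph{form of weight $k>0$} on $\cM$ is a holomorphic map $F:\widetilde\cM\to\Cset^N$ such that:
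\begin{itemize}
\item[(i)] the values of $F$ at two points over the same point of $\cM$ differ by a scalar factor of modulus one;
\item[(ii)] multiplying the flat charts by $e^z$ multiplies $F$ by $e^{-kz}$;
\item[(iii)] $|F|\leq C\sys^{-k}$ for some constant $C$.
\end{itemize}
\end{definition}

Where $F\neq0$, let $P$ be the orthogonal projection of $\Cset^N$ onto the line $\Cset F$. Put
$$H=\log\big(|F|^2\Area^k\big)\in[-\infty,\infty).$$
By (i) and (ii), $P$ and $H$ are functions on $\cM$, invariant under rotations and dilations.

The function $1/\sys$ is $\mu$-integrable, by Eskin--Masur \cite{EM}. So (iii) implies that the positive part of $H$ is $\mu$-integrable. This is the only use of (iii).

\subsection{A lower bound for correlations}

\begin{proposition}\label{p.corr}
Let $F$ be a form of weight $k$ that is non-zero $\mu$-almost everywhere. Then, for all $t\geq0$,
$$\int\tr\big(P(g_tx)P(x)\big)\,d\mu(x)\geq(\cosh t)^{-2k}.$$
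\end{proposition}

\begin{proof}
Fix $t>0$ and put $c=2k\log\cosh t$. Let
$$Mu(x)=\frac1{2\pi}\int_0^{2\pi}u(g_tr_\theta x)\,d\theta .$$

Take $x\in\widetilde\cM$ of area one with $F(x)\neq0$. For $|w|<1$, let $x_w$ be obtained by composing the flat charts of $x$ with $\zeta\mapsto\zeta+w\bar\zeta$. The periods of $x_w$ are affine functions of $w$, so $w\mapsto x_w\in\widetilde\cM$ is holomorphic. For $w=e^{2i\theta}\tanh t$, this linear map is $(\cosh t)^{-1}r_\theta g_tr_{-\theta}$. Hence $\Area(x_w)=(\cosh t)^{-2}$, and
$$P(x_w)=P(g_tr_{-\theta}x),\qquad \log|F(x_w)|^2=H(g_tr_{-\theta}x)+c .$$

The function $w\mapsto\log|\langle F(x_w),F(x)\rangle|^2$ is subharmonic, and its value at $0$ is $2H(x)$. So its mean over the circle $|w|=\tanh t$ is at least $2H(x)$. Since
$$\tr\big(P(x_w)P(x)\big)=\frac{|\langle F(x_w),F(x)\rangle|^2}{|F(x_w)|^2\,|F(x)|^2}\leq1,$$
we obtain
\begin{equation}\label{e.submean}
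0\geq\frac1{2\pi}\int_0^{2\pi}\log\tr\big(P(g_tr_\theta x)P(x)\big)\,d\theta\geq-c-(MH-H)(x).
\end{equation}

We claim that $\int(MH-H)\,d\mu\leq0$. By \eqref{e.submean}, $MH\geq H-c$. The truncations $H_n=\max(H,-n)$ are integrable, so $\int(MH_n-H_n)\,d\mu=0$ by invariance of $\mu$. They satisfy
$$MH_n\geq\max(MH,-n)\geq H_n-c .$$
By monotone convergence on each circle, $MH_n-H_n$ tends to $MH-H$ wherever $F\neq0$. Fatou's lemma gives the claim.

Now integrate \eqref{e.submean}. As $\mu$ and $P$ are rotation invariant, we get
$$\int\log\tr\big(P(g_tx)P(x)\big)\,d\mu(x)\geq-c .$$
Jensen's inequality completes the proof.
\end{proof}

\subsection{Balancing}

The next lemma is classical, see \cite{He, BLY}. We write $P_v$ for the orthogonal projection onto $\Cset v$.

\begin{lemma}\label{l.balance}
Let $\nu$ be a probability measure on $\mathbb P(\Cset^N)$ that gives mass zero to every hyperplane. Then there is $A\in SL(N,\Cset)$ with $\int P_{Av}\,d\nu(v)=\frac1N\mathrm{Id}$.
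\end{lemma}

\begin{proof}
Represent points by unit vectors, and let $\Phi(A)=\int\log|Av|\,d\nu(v)$. By compactness, there is $\varepsilon\in(0,1)$ such that
$$\nu\{v:|\langle v,e\rangle|<\varepsilon\}\leq\frac1{2N}$$
for all unit vectors $e$. If $e$ is the direction most expanded by $A$, then $|Av|\geq\|A\|\,|\langle v,e\rangle|$. Also $|Av|\geq\|A\|^{1-N}$ for every $v$, because $\det A=1$. These two bounds give
$$\Phi(A)\geq\tfrac12\log\|A\|+\log\varepsilon .$$
So $\Phi$ attains its minimum at some $A$. Differentiating $\Phi(e^{\tau B}A)$ at $\tau=0$ gives $\int\tr(BP_{Av})\,d\nu=0$ for every traceless Hermitian $B$. Thus $\int P_{Av}\,d\nu$ is a scalar matrix, and its trace is one.
\end{proof}

\subsection{Consequences for the spectrum}

Call $F$ \emph{non-degenerate} for $\mu$ if every non-trivial linear combination of its coordinates is non-zero $\mu$-almost everywhere. The Masur--Veech measure is in the Lebesgue class, and $\widetilde\cM$ is connected. So, for this measure, $F$ is non-degenerate as soon as its coordinates are linearly independent.

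\begin{proposition}\label{p.spectrum}
Let $F:\widetilde\cM\to\Cset^N$, $N\geq2$, be a form of weight $k$ that is non-degenerate for $\mu$. Then
\begin{equation}\label{e.gap}
\lambda_1(\mu)\leq\frac N{N-1}\,k .
\end{equation}
Moreover, for $0<\lambda<1/4$ and $t\geq0$,
\begin{equation}\label{e.count}
\cN(\mu,\lambda)\geq N\big((\cosh t)^{-2k}-\varphi_\lambda(t)\big).
\end{equation}
\end{proposition}

\begin{proof}
If $A$ is invertible, then $AF$ is again a form of weight $k$. By Lemma \ref{l.balance}, we may therefore assume $\int P\,d\mu=\frac1N\mathrm{Id}$.

Let $\sigma$ be the sum of the spectral measures of the entries of $P$. It is a probability measure, since $\sum_{i,j}|P_{ij}|^2=1$. By \eqref{e.spherical} and Proposition \ref{p.corr},
\begin{equation}\label{e.sigma}
\int\varphi_\lambda(t)\,d\sigma(\lambda)\geq(\cosh t)^{-2k}.
\end{equation}
By (S1) and Fatou's lemma, this gives
$$\int\lambda\,d\sigma(\lambda)\leq\lim_{t\to0}\frac{1-(\cosh t)^{-2k}}{t^2}=k .$$
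The constant part $\frac1N\mathrm{Id}$ of $P$ contributes the mass $1/N$ to $\sigma$. The remaining mass $1-1/N$ lies in $[\lambda_1(\mu),\infty)$. This proves \eqref{e.gap}.

By \eqref{e.sigma}, (S1) and (S2), we have $\sigma([0,\lambda])\geq(\cosh t)^{-2k}-\varphi_\lambda(t)$. To get \eqref{e.count}, it remains to show that $\sigma([0,\lambda])\leq\cN(\mu,\lambda)/N$.

Let $u\in L^2(\mu)$ have norm one, and set $B=\int P\,\bar u\,d\mu$. Since $P$ is a projection of rank one, $|\tr(PB^*)|^2\leq\tr(PBB^*)$. The Cauchy--Schwarz inequality gives
$$\tr(BB^*)=\int\tr(PB^*)\,\bar u\,d\mu\leq\Big(\int\tr(PBB^*)\,d\mu\Big)^{1/2}=\Big(\frac{\tr(BB^*)}N\Big)^{1/2}.$$
Hence $\sum_{i,j}|\langle P_{ij},u\rangle|^2=\tr(BB^*)\leq1/N$. We conclude by summing over an orthonormal basis of the spectral subspace for $[0,\lambda]$.
\end{proof}

\section{Simple singularities}\label{s.ADE}

\subsection{Review of the description of the components}\label{ss.review}

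Consider the following plane curve singularities $f_0(x,y)=0$, where $\ell\geq5$. With the weights shown, $f_0$ is homogeneous of degree equal to the Coxeter number $h$. We put $a=h/2-1$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c|c|c}
type & $f_0$ & weights of $x,y$ & $h$ & $a$ & $\cC$\\ \hline
$A_{\ell-1}$, $\ell=2g+1$ & $y^2-x^\ell$ & $1,\ \ell/2$ & $\ell$ & $g-\frac12$ & $\cH^{hyp}(2g-2)$\\
$A_{\ell-1}$, $\ell=2g+2$ & $y^2-x^\ell$ & $1,\ \ell/2$ & $\ell$ & $g$ & $\cH^{hyp}(g-1,g-1)$\\
$E_6$ & $y^3+x^4$ & $3,\ 4$ & $12$ & $5$ & $\cH^{odd}(4)$\\
$E_7$ & $y^3+yx^3$ & $4,\ 6$ & $18$ & $8$ & $\cH(3,1)$\\
$E_8$ & $y^3+x^5$ & $6,\ 10$ & $30$ & $14$ & $\cH^{even}(6)$
\end{tabular}
\end{center}

Let $n$ be the rank of the root system, $W$ its Weyl group and $V=\Cset^n$ the reflection representation. The miniversal deformation $f_b$, $b\in T=\Cset^n$, adds to $f_0$ a linear combination of monomials of degree less than $h$ that form a basis of the Jacobian ring. It is homogeneous when the coordinates of $b$ have as weights the fundamental degrees of $W$. In type $A$, for example,
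$$f_b=y^2-(x^\ell+b_2x^{\ell-2}+\dots+b_\ell),$$
and $b_j$ has weight $j$. We write $e^z\cdot b$ for the weighted scaling, and $\|b\|$ for the maximum of the numbers $|b_j|^{1/\mathrm{weight}(b_j)}$.

Let $C_b$ be the affine curve $f_b=0$, and let $T^\circ$ be the set of $b$ for which it is smooth. Adding one smooth point to each branch at infinity gives a family of compact curves $X_b$ over all of $T$. The form
$$\omega_b=\frac{dx}{\partial f_b/\partial y}$$
is holomorphic on the smooth locus of $X_b$. Its zeros are the points at infinity, with the orders shown in the last column. It has a pole on every branch through a singular point.

The weights of $x$ and $y$ add up to $h-a$. So the weighted scaling of $(x,y)$ by $e^z$ gives an isomorphism
\begin{equation}\label{e.scaling}
(X_b,e^{-az}\omega_b)\simeq(X_{e^z\cdot b},\omega_{e^z\cdot b}).
\end{equation}

We need three known facts.

\begin{itemize}
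\item[(F1)] The map $b\mapsto(X_b,\omega_b)$ is a finite orbifold covering $T^\circ\to\cC$. Every isomorphism between two of these translation surfaces is a scaling \eqref{e.scaling} with $z\in i\Rset$, possibly followed in type $A$ by the involution $y\mapsto-y$.
\item[(F2)] There is a graded isomorphism $T\simeq V/W$ under which $T^\circ$ is the image of the complement of the mirrors. If $v\in V$ lies over $b$, the singularities of $C_b$ have the types of the irreducible components of the system of roots vanishing at $v$. In particular, for $b\neq0$ their Milnor numbers add up to less than $n$.
\item[(F3)] The group $\mathcal B=\pi_1(T^\circ)$ is the Artin group of $W$, and $W$ is its quotient by the squares of the standard generators. In the monodromy representation $\rho$ of $\mathcal B$ on $H_1(X_b,\Zset)$, these generators act as the transvections along vanishing cycles that intersect according to the Dynkin diagram.
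\end{itemize}

For (F1) in types $A$, $E_6$ and $E_7$, see Looijenga--Mondello \cite{LM}. In type $E_8$ it is the Weierstrass normal form for pointed curves with semigroup $\langle3,5\rangle$, a case of Pinkham's theorem \cite{Pi}. Indeed, the surfaces in $\cH^{even}(6)$ are exactly those whose zero has this semigroup. For (F2) and (F3), see \cite{AGV, Sl}.

\subsection{Short saddle connections}

\begin{lemma}\label{l.sys}
There is a constant $C$ such that $\sys(X_b,\omega_b)\leq C\|b\|^{-a}$ for all $b\in T^\circ$.
\end{lemma}

\begin{proof}
By \eqref{e.scaling}, it suffices to bound $\sys$ on the intersection of $T^\circ$ with the compact set $\{\|b\|=1\}$. A saddle connection in the smooth locus of a fibre $X_b$ persists, with nearly the same length, in all nearby fibres. So it is enough to show that, for every $b\neq0$, the smooth locus $U$ of $X_b$ contains a saddle connection.

Suppose that it does not. The flat metric $|\omega_b|$ on $U$ is complete, since $\omega_b$ has a pole at every puncture. Each component of $U$ contains a point at infinity, since an affine curve has no compact component, and these points are the cone points. By completeness, every homotopy class of paths between cone points has a shortest representative. Unless it is constant, this representative is a chain of saddle connections.

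Therefore each component of $U$ is simply connected and contains exactly one point at infinity. It is not a sphere, because it carries a non-zero holomorphic $1$-form. So it is a sphere with one puncture. Thus the smooth locus of $C_b$ is a disjoint union of copies of $\Cset^*$, and $C_b$ has at least one singular point. Hence $\chi(C_b)\geq1$.

On the other hand, a smooth fibre has Euler characteristic $1-n$. So $\chi(C_b)=1-n+m$, where $m$ is the sum of the Milnor numbers of $C_b$. It follows that $m\geq n$, which contradicts (F2).
\end{proof}

\subsection{Reduction to homogeneous functions}

Let $\widetilde T$ be the universal cover of $T^\circ$. By (F1), it is also the universal cover of every $\cC[q]$. The scaling $b\mapsto e^z\cdot b$ lifts to an action of $z\in\Cset$ on $\widetilde T$.

\begin{proposition}\label{p.reduction}
Let $d>0$, $q\geq1$ and $N\geq2$. Let $F:\widetilde T\to\Cset^N$ be holomorphic, with linearly independent coordinates. Assume that:
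\begin{itemize}
\item[(1)] scaling by $z$ multiplies $F$ by $e^{dz}$, and $|F|\leq C\|b\|^d$;
\item[(2)] every $\gamma\in\mathcal B$ with $\rho(\gamma)\equiv\pm\mathrm{Id}\pmod q$ multiplies $F$ by a scalar of modulus one.
\end{itemize}
Then $F$ is a form of weight $d/a$ on $\cC[q]$, and
$$\lambda_1(\cC[q])\leq\frac N{N-1}\cdot\frac da .$$
\end{proposition}

\begin{proof}
Parallel transport marks the homology of the surfaces over $\widetilde T$. The isomorphisms \eqref{e.scaling} respect these markings, by continuity in $z$. The hyperelliptic involution acts on homology as $-\mathrm{Id}$. By (F1), two points of $\widetilde T$ over the same point of $\cC[q]$ thus differ by a scaling with $z\in i\Rset$ and an element $\gamma\in\mathcal B$ with $\rho(\gamma)\equiv\pm\mathrm{Id}\pmod q$. Together with (1) and (2), this gives condition (i) of Definition \ref{d.form}.

Condition (ii), with $k=d/a$, follows from (1) and \eqref{e.scaling}. Condition (iii) follows from (1) and Lemma \ref{l.sys}. The inequality is then \eqref{e.gap}.
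\end{proof}

\section{Levels}\label{s.levels}

We keep the notation of Section \ref{s.ADE} and apply Proposition \ref{p.reduction} to four kinds of functions. In each case the coordinates of $F$ are homogeneous and integral over the ring of polynomials on $T$. Hence they are bounded on $\{\|b\|=1\}$, and (1) holds. Only condition (2) needs to be checked.

\subsection{The case $q=1$}

Take type $A_{\ell-1}$ and an integer $d$ with $4\leq d\leq\ell$. Let $F$ list all the monomials of weight $d$ in $b_2,\dots,b_\ell$. They are single valued on $T^\circ$, so (2) holds with $q=1$.

For $d=4$ we have $F=(b_2^2,b_4)$ and $N=2$. Hence
$$\lambda_1(\cC_g)\leq\frac8a\leq\frac{16}{2g-1},$$
which is Theorem \ref{t.A}(d).

For general $d$, the number $N$ counts the partitions of $d$ with no part equal to $1$. The Hardy--Ramanujan formula gives $\log N\sim\pi\sqrt{2d/3}$. Fix $0<\kappa<s<1/2$ and put $\lambda=s(1-s)$. By (S2), there is $t$ such that
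$$\delta:=(\cosh t)^{-2\kappa}-\varphi_\lambda(t)>0 .$$
Neither $t$ nor $\delta$ depends on $g$. For large $g$, take $d=\lfloor\kappa a\rfloor$. The weight of $F$ is then at most $\kappa$, so \eqref{e.count} gives $\cN(\cC_g,\lambda)\geq\delta N$. Since $a\sim g$, letting $g\to\infty$ and then $\kappa\to s$ proves Theorem \ref{t.A}(e).

\subsection{The case $q=2$}

Take any of the types. Let $F:\widetilde T\to V$ be a lift of the map $\widetilde T\to T\simeq V/W$. Its image is open, so its coordinates are independent. Here $N=n$ and $d=1$, and $\mathcal B$ acts on $F$ through $W$.

The square of a transvection is trivial modulo $2$. By (F3), $\rho$ modulo $2$ therefore factors through $W$. Its image is not abelian, since two of the vanishing cycles meet once. For $W=S_\ell$ with $\ell\geq5$, and for $W(E_6)$, $W(E_7)$ and $W(E_8)$, a normal subgroup with non-abelian quotient is contained in $\{\pm\mathrm{Id}\}$. So (2) holds with $q=2$, and
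$$\lambda_1(\cC[2])\leq\frac n{(n-1)a}.$$
For $E_6$, $E_7$ and $E_8$ the right-hand side is $6/25$, $7/48$ and $4/49$. This proves Theorem \ref{t.A}(c).

\begin{remark}
In type $A$ the bound is $2(\ell-1)/(\ell-2)^2$, which is less than $1/4$ for $\ell\geq11$. So both hyperelliptic components violate the conjecture at level $2$ for all $g\geq5$.
\end{remark}

\subsection{The case $q=4$}

Take type $A_{\ell-1}$ with $\ell=2g+1$. Write $C_b$ as $y^2=\prod_i(x-x_i)$, and let
$$F=\big(\sqrt{x_i-x_j}\,\big)_{i<j}.$$
Here $N=g(2g+1)$ and $d=1/2$. The group $\mathcal B$ is the braid group on $\ell$ strands. A pure braid multiplies $\sqrt{x_i-x_j}$ by $(-1)^{m_{ij}}$, where $m_{ij}$ is the linking number of the strands $i$ and $j$. These characters are distinct, so the coordinates of $F$ are independent.

Condition (2) follows from a known computation (compare \cite{BM}), which we include. Identify $H_1(X_b,\Fset_2)$ with the space $E\subset\Fset_2^\ell$ of vectors whose coordinates add up to zero. Braids act on $E$ by permuting coordinates. So a braid $\gamma$ with $\rho(\gamma)\equiv\pm\mathrm{Id}\pmod4$ is pure.

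On pure braids, the map $\gamma\mapsto\frac12(\rho(\gamma)-\mathrm{Id})\bmod2$ is a homomorphism to $\mathrm{End}(E)$. The intersection form identifies $\mathrm{End}(E)$ with $E\otimes E$. The standard pure generator that links the strands $i$ and $j$ acts as the square of a transvection, along a cycle of class $e_i+e_j\in E$. So the homomorphism is
$$\gamma\longmapsto\sum_{i<j}m_{ij}\,(e_i+e_j)\otimes(e_i+e_j).$$
For $i<j$, the coefficient of $e_i\otimes e_j$ is $m_{ij}$. Thus $\rho(\gamma)\equiv\mathrm{Id}\pmod4$ forces all the $m_{ij}$ to be even, and then $\gamma$ fixes $F$.

The full twist is the scaling by $z=2\pi i$. It multiplies $F$ by $-1$. As $\ell$ is odd, its monodromy is $y\mapsto-y$, which acts on homology as $-\mathrm{Id}$. Composing with it, we see that $\rho(\gamma)\equiv-\mathrm{Id}\pmod4$ implies that $\gamma$ multiplies $F$ by $-1$.

So (2) holds with $q=4$, and
$$\lambda_1(\cH^{hyp}(2g-2)[4])\leq\frac N{N-1}\cdot\frac1{2g-1}.$$
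For $g\geq3$ we have $N\geq21$. This proves Theorem \ref{t.A}(b).

\subsection{The exceptional case: $\cH(2)$ and $q=3$}\label{ss.three}

Take type $A_4$, so that $a=3/2$ and $\mathcal B$ is the braid group on five strands. The preceding bounds all exceed $1/4$ in this case. We replace $W$ by the complex reflection group $G=G_{32}\subset U(4)$ of the Shephard--Todd list. Its relation with level $3$ structures in genus two goes back to Burkhardt and Maschke, see \cite{Hu}. We use the following results.
\begin{itemize}
\item The group $G$ has order $155520$ and fundamental degrees $12,18,24,30$. Its reflections have order $3$, and its centre consists of six scalar matrices.
\item The basic invariants of $G$ can be chosen so that its discriminant is that of type $A_4$ (Orlik--Solomon \cite{OS}). They then define a quotient map $\pi:\Cset^4\to T$ with $\pi(e^zv)=e^{6z}\cdot\pi(v)$, and $\pi^{-1}(T^\circ)$ is the complement of the mirrors.
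\item The quotient of $\mathcal B$ by the cubes of the standard generators has order $155520$ (Coxeter \cite{Co}).
\item The reduction of $\rho$ modulo $3$ maps $\mathcal B$ onto $Sp(4,\Fset_3)$ (A'Campo \cite{AC}).
\end{itemize}

Let $F:\widetilde T\to\Cset^4$ be a lift through $\pi$. Its image is open, and we have $N=4$ and $d=1/6$. The group $\mathcal B$ acts on $F$ through a surjection $\mathcal B\to G$ that sends the standard generators to reflections. Comparing orders, we see that $G$ is the quotient of $\mathcal B$ by the cubes of these generators.

The cube of a transvection is trivial modulo $3$. So $\rho$ induces a surjection
$$G\longrightarrow PSp(4,\Fset_3).$$
The target has order $25920$, so the kernel has order $6$. The target has trivial centre, so the kernel contains the six scalar matrices, and hence consists of them. This is condition (2) with $q=3$.

Therefore $F$ is a form of weight $d/a=1/9$ on $\cH(2)[3]$, and
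$$\lambda_1(\cH(2)[3])\leq\frac43\cdot\frac19=\frac4{27}.$$
This proves (a) and completes the proof of Theorem \ref{t.A}.

\subsection{Other invariant measures}

We prove Theorem \ref{t.B}. Let $\mu$ be an ergodic invariant probability measure on $\cH(2)[3]$. Let $F$ be the form of Subsection \ref{ss.three}, which vanishes nowhere. Let $V_0\subset\Cset^4$ be the smallest linear subspace that contains $F(x)$ for $\mu$-almost every $x$. By continuity, it contains $F(x)$ for all $x$ in the support of $\mu$.

The line $\Cset F(x)$ determines $b$ up to scaling, and so determines the Riemann surface underlying $x$. This surface is not constant along a Teichm\"uller disc. Hence $\dim V_0\geq2$.

Let $V_1$ be a hyperplane of $V_0$, and suppose that $F(x)\in V_1$ on a set of positive measure. By Fubini's theorem, for a set of $x$ of positive measure, $F$ takes values in $V_1$ on a subset of positive area of the Teichm\"uller disc of $x$. As $F$ is holomorphic, it then does so on the whole disc. This property of $x$ is $SL(2,\Rset)$-invariant, so it holds almost everywhere by ergodicity. This contradicts the minimality of $V_0$.

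The orthogonal projection of $F$ to $V_0$ is thus a form of weight $1/9$ that is non-degenerate for $\mu$. By \eqref{e.gap}, $\lambda_1(\mu)\leq2/9$. Finally, on a hyperbolic surface of finite area the spectrum below $1/4$ consists of eigenvalues, which gives the statement on Teichm\"uller curves. \qed

\section{Quadratic differentials}\label{s.quadratic}

\subsection{Setting}

Fix $g\geq2$. Let $\psi$ be the cotangent line bundle on the moduli space $\overline M_{g,1}$ of stable pointed curves, that is, the relative dualizing sheaf of the universal curve. It is nef and big \cite{ACG}. So, for some $j=j(g)$, the bundle $\psi^j$ has two linearly independent sections $s_1,s_2$. We regard them as homogeneous functions of degree $j$ of a tangent vector at the marked point.

\begin{lemma}\label{l.koebe}
There is a constant $C$ such that $|s_i(\phi'(0))|\leq C$ for every injective holomorphic map $\phi$ from the unit disc to a compact Riemann surface of genus $g$.
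\end{lemma}

\begin{proof}
Let $\phi_m$ be a sequence of such maps, with targets $X_m$. By compactness, we may assume that $(X_m,\phi_m(0))$ converges to a point of the universal curve $\overline M_{g,1}$.

Choose a chart around that point. If it is a smooth point of its fibre, then $\psi$ is generated by $d\xi$, where $\xi$ is a coordinate on the fibres. If it is a node, with equation $\xi\xi'=\tau$, then $\psi$ is generated by $d\xi/\xi$.

The hyperbolic metrics of the $X_m$ converge away from the nodes. So the distance from $\phi_m(0)$ to the boundary of the chart is bounded below. By the Schwarz--Pick lemma, the $\phi_m$ send a fixed smaller disc into the chart.

In the first case, Cauchy's estimate bounds $(\xi\circ\phi_m)'(0)$. In the second, $\xi\circ\phi_m$ is univalent and omits $0$, so Koebe's theorem bounds $(\xi\circ\phi_m)'(0)/\xi(\phi_m(0))$. In both cases the sequence $s_i(\phi_m'(0))$ is bounded.
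\end{proof}

\subsection{Proof of Theorem \ref{t.C}}

Let $n\geq2g$ and $m=4g-4+n$. For every pointed curve $(X,p)$, the linear system $|mp-2K_X|$ has degree $n$. It is therefore non-special and free of base points, so its general member is reduced and avoids $p$. Hence $\cQ=\cQ(m,-1^n)$ is a $\Cset^*$-bundle over a Zariski open subset of a projective bundle over $M_{g,1}$. It is connected, and it maps onto $M_{g,1}$.

Near its zero $p$, a differential in $\cQ$ equals $u^m\,du^2$ in a coordinate $u$ that is unique up to a root of unity. The vector $v=\partial/\partial u$ at $p$ depends holomorphically on the point of $\widetilde\cQ$. Set
$$F=(s_1(v),s_2(v)),\qquad k=\frac{2j}{m+2}.$$

Condition (i) of Definition \ref{d.form} holds because $v$ is defined up to a root of unity. Multiplying the flat charts by $e^z$ multiplies $v$ by $e^{-2z/(m+2)}$, which gives (ii).

The open flat ball of radius $\sys/2$ around $p$ is embedded. It is the disc $|u|<R$, where $R$ is a constant multiple of $\sys^{2/(m+2)}$. Lemma \ref{l.koebe} gives $|F|\leq C'R^{-j}$, which is (iii).

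The two coordinates of $F$ are independent, because $\cQ$ maps onto $M_{g,1}$. By \eqref{e.gap},
$$\lambda_1(\cQ)\leq\frac{4j}{m+2}\leq\frac{4j(g)}n .$$
This proves Theorem \ref{t.C}. \qed

\end{document}
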